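# Most hierarchical N-body systems are stable: Arnold's theorem for arbitrary masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Newtonian $N$-body problem in space, with any $N\ge3$ and any positive masses, and arrange the bodies in any hierarchy of nested binaries. We prove that, as the natural time scales of the hierarchy separate, the proportion of initial conditions lying on invariant KAM tori tends to one. No smallness of masses, eccentricities or inclinations is assumed. In particular, for all masses, the bounded collision-free motions have positive Lebesgue measure. A hierarchical system with log-uniform semi-major axes is stable for all time with probability tending to one as the range of scales grows.

## 1. Introduction

### 1.1 Results

Fix masses $m_1,\dots,m_N>0$, $N\ge 3$, with positions $q_i\in\mathbb R^3$. The centre of mass is at rest and the gravitational constant is $1$.

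A *hierarchy* is a rooted binary tree whose leaves are the bodies. Let $V$ be the set of its $N-1$ internal vertices; from now on "vertex" and "child" refer to $V$. We write $r$ for the root, $p(v)$ for the parent of $v$, and $u<w$ if $u$ is a strict descendant of $w$. A vertex $v\ne r$ also labels the *edge* from $v$ to $p(v)$.

The bodies below $v$ split into two clusters $v^\pm$, of masses $M_v^\pm$. Let $x_v$ be the vector from the barycentre of $v^-$ to that of $v^+$. Put $M_v=M_v^++M_v^-$, $\mu_v=M_v^+M_v^-/M_v$ and $y_v=\mu_v\dot x_v$. In these Jacobi coordinates the Hamiltonian is

$$H=\sum_{v}\Big(\frac{|y_v|^2}{2\mu_v}-\frac{\mu_vM_v}{|x_v|}\Big)+W,$$

$$W=\sum_w\Big(U_w+\frac{\mu_wM_w}{|x_w|}\Big),\qquad U_w=-\sum_{i\in w^+,\,j\in w^-}\frac{m_im_j}{|q_i-q_j|}.$$

Let $a=(a_v)$ be positive numbers with $a_v<a_{p(v)}$. The *cell* $\mathcal C(a)$ is the set of states in which each $(x_v,y_v)$ describes a Kepler ellipse with semi-major axis in $(a_v,2a_v)$. It contains all eccentricities, orientations and phases, and has finite Liouville measure.

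To $a$ we attach $3N-5$ *rates*:

$$n_v=a_v^{-3/2}\quad(v\in V),\qquad \nu_v=\frac{a_v^{3/2}}{a_{p(v)}^{3}},\quad \eta_v=\frac{a_v^{2}}{a_{p(v)}^{7/2}}\quad(v\ne r).$$

Up to constants, $n_v$ is the orbital frequency, $\nu_v$ is the rate at which the parent's tide deforms orbit $v$, and $\eta_v$ is the rate at which orbit $v$ makes the parent's pericentre turn. We call $a$ **$(\delta,K)$-separated** if, for any two of these rates, the ratio of the smaller to the larger lies in $[\delta^K,\delta]$.

A *KAM torus* is a real-analytic invariant torus on which the flow is analytically conjugate to a Diophantine linear flow.

**Theorem A.** *Fix $N\ge3$, positive masses, a hierarchy, $K\ge1$ and $\beta>0$. There are $\delta_0,c>0$ such that the following holds whenever $\delta<\delta_0$ and $a$ is $(\delta,K)$-separated.*

*Outside a subset of relative measure at most $\beta$, every point of $\mathcal C(a)$ lies on a KAM torus of dimension $3N-4$ contained in $\mathcal C(a)$. Along these solutions, for all time, the semi-major axis of each orbit $v$ varies by at most $\beta a_v$, and all eccentricities stay in $[c,1-c]$.*

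*The same holds for the planar problem, with tori of dimension $2N-2$.*

For $N=3$ the hypothesis only says that the ratio of the two semi-major axes is large (take $K=7$). In general it excludes thin cones around finitely many hyperplanes in the space of the $\log a_v$. It therefore disappears from the next two statements.

**Corollary B.** *For every $N\ge3$ and all positive masses, the initial conditions of bounded, collision-free, quasi-periodic solutions contain a set of infinite Lebesgue measure. They contain a set of positive measure on every negative energy level.*

**Corollary C.** *Fix the masses and the hierarchy. Choose the logarithms of the semi-major axes uniformly in $\{s\in[0,L]^V: s_v<s_{p(v)}\}$ (Öpik's law). Independently, choose the eccentricities, orbital frames and mean anomalies from any fixed absolutely continuous law. Then the probability that the solution lies on a KAM torus tends to $1$ as $L\to\infty$.*

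### 1.2 Previous results

*Small masses.* Arnold's theorem gives a positive measure of quasi-periodic motions for small planets on nearly circular, nearly coplanar orbits. It was proved by Arnold [A] for three bodies in the plane and by Robutel [R] for three bodies in space. The general case is due to Herman and Féjoz [F2] and to Chierchia and Pinzari [CP]. Pinzari [P2] obtained tori away from circular coplanar motion for well-spaced planets, still with small masses.

*Three bodies with arbitrary masses.* KAM tori in the hierarchical regime were constructed by Jefferys and Moser [JM], Féjoz [F1], Zhao [Z], and Palacián, Sayas and Yanguas [PSY].

*Any number of bodies with arbitrary masses.* In 2014 Féjoz announced the existence of KAM tori near ellipses of increasingly large semi-major axes; see the account in [BFM]. I know of no published proof.

Corollary B proves the existence of KAM tori for all masses. Theorem A and Corollary C go further: they treat every hierarchy, impose no restriction on eccentricities or inclinations, and give asymptotically full measure.

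Stability cannot be expected for all initial conditions, since Clarke, Féjoz and Guardia [CFG] found diffusing orbits in the hierarchical four-body problem. Some separation of the rates also appears necessary, since numerical work shows large-scale secular chaos when two rates $\nu_v$ are comparable [HPAP, HL]. The bound $\delta^K$ is a technical restriction of our proof, and we do not compute $\delta_0$.

### 1.3 Method

Our starting point is Pinzari's paper [P1]. It studies partial averages of the Newtonian potential and asks whether their integrability leads to quasi-periodic motions. We use the degree-two cases of two facts studied there: Harrington's cancellation [H], and the fact that a circular average of a Legendre polynomial is again a Legendre polynomial. These are (6.1) and (6.2) below. They imply that, if the angles are averaged in order of decreasing speed, every orbit sees an axisymmetric tide when its turn comes.

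The difficulty is that speed and energy order the variables differently. An error term from a fast interaction can be much larger than the whole Hamiltonian of a slow variable. Section 2 proves a KAM theorem that only needs control of each partial derivative of $H$ on its own scale. Sections 3 and 4 construct coordinates in which this control holds. Sections 5 and 6 establish integrability and twist.

Normalising to high order before applying a KAM theorem is a classical device [A, F1, Z]. For other multiscale KAM theorems see [HLY, P2].

## 2. A multiscale KAM theorem

We use the following form of the classical theorem. It is [BC1, Theorem 1], combined with the bound $\lambda\le 2\,d!/\mu$ proved there.

**KAM theorem.** *Let $d\ge2$, let $D\subset\mathbb R^d$ be bounded, and let $0<\alpha\le1$. Let $h(I)$ and $f(I,\theta)$ be real-analytic on the complex $\alpha$-neighbourhood of $D\times\mathbb T^d$. Put*

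$$M=\sup\|h''\|,\qquad \mu=M^{-d}\inf_D|\det h''|,\qquad \epsilon=\frac{\sup|f|}{M\alpha^2}.$$

*Suppose $\mu>0$ and $\epsilon\le c_d\,\mu^8\alpha^{4(d+1)}$. Then the $d$-dimensional KAM tori of $h+f$ lying in the real $\alpha$-neighbourhood cover $D\times\mathbb T^d$, up to a set of measure at most*

$$C_d\max(\alpha,\operatorname{diam}D)^d\,\mu^{-d-5}\alpha^{-3(d+1)}\sqrt\epsilon .$$

Split $z=(I,\theta)\in\mathbb R^d\times\mathbb T^d$ into blocks $z_k=(I_k,\theta_k)$, $k=1,\dots,m$. Write $\partial_k$ for the gradient in $z_k$. Let $\langle F\rangle_k$ be the average of $F$ over $\theta_1,\dots,\theta_k$, with $\langle F\rangle_0=F$ and $\langle F\rangle=\langle F\rangle_m$.

**Theorem 2.1.** *Fix a compact box $B\subset\mathbb R^d$, constants $C_0,K_0,\beta>0$, and real-analytic functions $f_1,\dots,f_m$, bounded on a complex neighbourhood $\mathcal U$ of $B\times\mathbb T^d$. Assume:*

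* **(I)** *For each $k$, $\langle f_k\rangle_{k-1}$ is independent of $\theta_k$, and $\partial_{I_k}\langle f_k\rangle_{k-1}=c_k(I,\theta)\,w_k(I)$. Here $c_k$ and $w_k$ are real-analytic, and $c_k$ is a scalar function without zeros on $B\times\mathbb T^d$.*
* **(T)** *The map $I\mapsto(\partial_{I_k}\langle f_k\rangle)_{k=1}^m$ has nonzero Jacobian determinant on $B$.*

*Then there is $\varepsilon_0>0$ with the following property. Let $\varepsilon<\varepsilon_0$ and $\lambda_k,E_k\in[\varepsilon^{K_0},\varepsilon^{-K_0}]$, and put $\omega_k=E_k/\lambda_k$. Let $H$ be real-analytic on $\mathcal U$. Suppose that for all $k$*

$$\omega_{k+1}\le C_0\varepsilon\,\omega_k,\qquad |E_k^{-1}\partial_kH-\partial_kf_k|\le C_0\varepsilon\ \text{ on }\mathcal U. \tag{2.1}$$

*Then, for the symplectic form $\sum\lambda_k\,dI_k\wedge d\theta_k$, the set $B\times\mathbb T^d$ is filled up to Lebesgue measure $\beta$ by $d$-dimensional KAM tori of $H$ contained in it. On each of them $I$ varies by at most $\beta$.*

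No ordering of the $E_k$ or of the $\lambda_k$ is assumed.

**Proof.** Put $L=\log(1/\varepsilon)$ and $\rho=L^{-2d-3}$. An integer $S$, independent of $\varepsilon$, will be chosen at the end. We write $X\lesssim Y$ if $X\le L^AY$ for small $\varepsilon$, with $A$ depending only on $S$ and the fixed data.

*Step 1: localisation.* By (I) and (T), $\langle c_k\rangle w_k$ is the $k$-th component of a local diffeomorphism. Hence there is $\gamma>0$ such that the set

$$B_\gamma=\{I\in B:\ |l\cdot w_k(I)|\ge\gamma|l|^{-d}\text{ for all $k$ and all integer vectors }l\ne0\}$$

satisfies $\operatorname{meas}((B\setminus B_\gamma)\times\mathbb T^d)<\beta/2$.

Take a grid of cubes of side $\rho$. It suffices to show, uniformly for cubes $\Box\subset B$ meeting $B_\gamma$, that tori contained in $\Box\times\mathbb T^d$ fill a proportion $1-o(1)$ of it.

Fix such a cube and a small constant $s_0>0$. Let $\mathcal D_t$ be the product of the complex $t\rho$-neighbourhood of $\Box$ and the strip $|\operatorname{Im}\theta|<ts_0$. On $\mathcal D_1$ the functions $c_k$ are bounded away from zero, and

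$$|l\cdot w_k|\ge\tfrac12\gamma L^{-2d}\qquad(0<|l|\le L^2). \tag{2.2}$$

We shall decrease $t$ a bounded number of times, by fixed amounts, keeping $t>1/2$. Each Cauchy estimate then costs a factor $\lesssim1$.

*Step 2: a seminorm.* Write $|\cdot|$ for the supremum on the current domain and put

$$\|F\|=\max_iE_i^{-1}|\partial_iF|.$$

By (2.1), $\|H\|\lesssim 1$. The Poisson bracket is $\sum_j\{F,G\}_j$, where

$$\{F,G\}_j=\lambda_j^{-1}(\partial_{\theta_j}F\cdot\partial_{I_j}G-\partial_{I_j}F\cdot\partial_{\theta_j}G).$$

Differentiate, and apply Cauchy's estimate to $\partial_iF$ and $\partial_iG$. On passing from $\mathcal D_t$ to $\mathcal D_{t-\Delta}$ we get

$$|\partial_i\{F,G\}_j|\le\frac{C}{\rho\Delta\,\lambda_j}\big(|\partial_iF|\,|\partial_jG|+|\partial_jF|\,|\partial_iG|\big). \tag{2.3}$$

*Step 3: eliminating one block of angles.* Starting from $H_0=H$, we construct real symplectic maps $\Phi_k$ and functions $H_k$, independent of $\theta_1,\dots,\theta_k$, such that

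$$H_{k-1}\circ\Phi_k=H_k+\mathcal R_k,\qquad\|H_k-\langle H\rangle_k\|\lesssim\varepsilon,\qquad\|\mathcal R_k\|\lesssim\varepsilon^S. \tag{2.4}$$

Suppose $H_{k-1}$ has been constructed. All functions in this step are independent of $\theta_1,\dots,\theta_{k-1}$, so only the brackets with $j\ge k$ occur.

Put $E'_k=\varepsilon E_k$ and $E'_i=E_i$ for $i\neq k$, and let $\|\cdot\|'\ge\|\cdot\|$ be the corresponding seminorm. We have $E'_j/\lambda_j\le C\varepsilon\omega_k$ for all $j\ge k$. So (2.3) gives

$$\|\{F,G\}\|'\le\frac{C\varepsilon\omega_k}{\rho\Delta}\,\|F\|'\|G\|'. \tag{2.5}$$

Write $H_{k-1}=\mathcal N_0+P_0$, where $\mathcal N_0$ is the $\theta_k$-average. By (I), (2.1) and the induction hypothesis, $|\partial_{\theta_k}P_0|\lesssim\varepsilon E_k$. Since $P_0$ has mean zero, $|P_0|\lesssim\varepsilon E_k$. Cauchy's estimate gives the same bound for $\partial_{I_k}P_0$. Thus $\|P_0\|'\lesssim1$.

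Suppose we have reached a Hamiltonian $\mathcal N_s+P_s$, with $\mathcal N_s$ independent of $\theta_k$ and

$$\|\mathcal N_s-\mathcal N_0\|\lesssim\varepsilon,\qquad\|P_s\|'\lesssim\varepsilon^s.$$

Expand $P_s=\sum_lP_{s,l}\,e^{\mathrm i l\cdot\theta_k}$, and let $\tilde P$ be the sum over $0<|l|\le L^2$. The tail $P^{>}$, the sum over $|l|>L^2$, is smaller than any power of $\varepsilon$ on a smaller strip.

Put $\Omega=E_k^{-1}\partial_{I_k}\mathcal N_s$. Then $|\Omega-c_kw_k|\lesssim\varepsilon$. By (2.2), $|(l\cdot\Omega)^{-1}|\lesssim1$ for $0<|l|\le L^2$. Define

$$\chi=\sum_{0<|l|\le L^2}\frac{P_{s,l}\,e^{\mathrm i l\cdot\theta_k}}{\mathrm i\,\omega_k\,l\cdot\Omega},\qquad\text{so that}\quad\{\mathcal N_s,\chi\}_k=-\tilde P.$$

The terms of $\tilde P$ are $\lesssim\varepsilon^sE'_k$, and their $\partial_i$-derivatives are $\lesssim\varepsilon^sE'_i$. Cauchy's estimate for $\partial_i\mathcal N_s$ gives $|\partial_i\Omega|\lesssim E_i/E_k$. Since $E'_kE_i/E_k\le E'_i$, we obtain

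$$\omega_k|\chi|\lesssim\varepsilon^sE'_k,\qquad\omega_k\|\chi\|'\lesssim\varepsilon^s. \tag{2.6}$$

Let $Y=\sum_{j>k}\{\mathcal N_s,\chi\}_j$. For $i\ne k$, (2.3) and (2.6) give $|\partial_iY|\lesssim\varepsilon^{s+1}E_i$. Also $|Y|\lesssim\sum_{j>k}\omega_j|\chi|\lesssim\varepsilon^{s+1}E'_k$, which bounds $\partial_kY$ by Cauchy's estimate. Hence $\|Y\|'\lesssim\varepsilon^{s+1}$.

The flow of $\chi$ fixes $I_j$ for $j<k$. For complex times of modulus at most $2$, it moves each $z_j$ with $j\ge k$ by $\lesssim\varepsilon$. It may move $\theta_j$, $j<k$, by an amount $\lesssim\omega_j/\omega_k\le\varepsilon^{-4K_0}$, but no function in this step depends on those angles.

Put $\mathcal L=\{\cdot,\chi\}$. The time-one map transforms $\mathcal N_s+P_s$ into $\mathcal N_{s+1}+P_{s+1}$, where $\mathcal N_{s+1}=\mathcal N_s+P_{s,0}$ and

$$P_{s+1}=P^>+Y+\sum_{q\ge1}\frac{\mathcal L^qP_s}{q!}+\sum_{q\ge1}\frac{\mathcal L^q(Y-\tilde P)}{(q+1)!}.$$

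Applying (2.5) $q$ times, with loss $\Delta/q$ each time, gives $\|\mathcal L^qF\|'/q!\le(L^A\varepsilon)^q\|F\|'$. Therefore $\|P_{s+1}\|'\lesssim\varepsilon^{s+1}$. Since $P_{0,0}=0$, we also have $\|\mathcal N_{s+1}-\mathcal N_0\|\lesssim\varepsilon$.

After $S$ steps, (2.4) holds with $H_k=\mathcal N_S$ and $\mathcal R_k=P_S$.

*Step 4: conclusion.* Put $\Phi=\Phi_1\circ\dots\circ\Phi_m$ and $h=H_m$. Then

$$H\circ\Phi=h(I)+\mathcal R,\qquad\mathcal R=\sum_k\mathcal R_k\circ\Phi_{k+1}\circ\dots\circ\Phi_m.$$

Each $\Phi_k$ sends real points to real points and moves $I$ by $\lesssim\varepsilon$. Its derivative on $\mathcal D_{1/2}$ is at most $\varepsilon^{-4K_0-1}$. Put $b=m(4K_0+1)+1$. On the complex $\varepsilon^b$-neighbourhood of $\Box\times\mathbb T^d$, all the compositions therefore stay in $\mathcal D_{1/2}$. There, after subtracting a constant, $|\mathcal R|\lesssim\varepsilon^{S-K_0}$.

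By (2.1) and (2.4), $|E_k^{-1}\partial_{I_k}h-\partial_{I_k}\langle f_k\rangle|\lesssim\varepsilon$. By Cauchy's estimate and (T), the matrix $(E_k^{-1}\partial_{I_j}\partial_{I_k}h)$ is bounded and its determinant is bounded away from zero.

Shrink $\Box$ by a margin $\sqrt\varepsilon$ and pass to the canonical actions $\lambda_kI_k$. Apply the KAM theorem with $\alpha=\varepsilon^{b+K_0}$. The quantities $\alpha$, $M$, $\mu$, and the diameter and volume of the domain, all lie between two powers of $\varepsilon$ whose exponents *do not depend on $S$*. For $S$ large the theorem therefore applies, and the exceptional set has relative measure $o(1)$.

Finally, $\Phi$ is injective, preserves volume and moves $I$ by $o(\sqrt\varepsilon)$. It carries these tori to KAM tori of $H$ inside $\Box\times\mathbb T^d$. ∎

## 3. Coordinates adapted to the rates

From now on $a$ is $(\delta,K)$-separated and $\varepsilon=\delta^{1/3}$. By scaling we may assume $\min a_v=1$, so that $a_v\le\varepsilon^{-2K}$. The rates can be ordered in only finitely many ways, and we fix one ordering.

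Put $\lambda_v=\mu_v\sqrt{M_va_v}$. If $a_u<a_w$, then $a_u/a_w\le\varepsilon^2$ and $\lambda_u/\lambda_w=O(\varepsilon)$.

### 3.1 Delaunay variables

Let $R_1,R_3$ be the rotations about the basis vectors $\mathbf e_1,\mathbf e_3$. Describe orbit $v$ by its semi-major axis $a_v\Lambda_v^2$, the length $\lambda_vG_v$ of its angular momentum, its mean anomaly $\ell_v$, and a frame $F_v\in SO(3)$. Here $F_v\mathbf e_1$ points to the pericentre and $F_v\mathbf e_3$ points along the angular momentum. Then

$$X_v:=x_v/a_v=F_v\,\xi(\Lambda_v,G_v,\ell_v),$$

where $\xi\in\mathbb R^2\times\{0\}$ is analytic for $0<G<\Lambda$.

Define the vector-valued one-form $\varpi$ on $SO(3)$ by $dF\,F^{-1}x=\varpi(F)\times x$, and put $\vartheta(F)=F\mathbf e_3\cdot\varpi(F)$. From $\varpi(FF')=\varpi(F)+F\varpi(F')$ we get

$$\vartheta(FR_3(g))=\vartheta(F)+dg,\qquad\vartheta(FR_1(i))=FR_1(i)\mathbf e_3\cdot\varpi(F). \tag{3.1}$$

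In particular $\vartheta(R_3(\zeta)R_1(i)R_3(g))=dg+\cos i\,d\zeta$. So the classical fact that Delaunay's variables are canonical reads

$$\sum_v dy_v\wedge dx_v=d\sum_v\lambda_v\big(\Lambda_v\,d\ell_v+G_v\,\vartheta(F_v)\big). \tag{3.2}$$

In Delaunay's variables, with $Z=G\cos i$, the cell $\mathcal C(a)$ is, up to a null set,

$$\mathcal O=\big(\{1<\Lambda<\sqrt2,\ |Z|<G<\Lambda\}\times\mathbb T^3\big)^V.$$

Liouville measure is $\prod\lambda_v^3$ times Lebesgue measure.

### 3.2 Groups

We use a variant of Deprit's reduction [D], in which the angular momenta are added in the order dictated by the rates.

Start with the vertices of $V$ and no edges. Insert the edges one at a time, in order of decreasing $\nu_v$. A *group* is a connected component that occurs at some stage, and its *top* is its highest vertex.

The edge $v$ joins a group $A_v$, with top $v$, to a group $B_v\ni p(v)$. Let $\sigma(v)$ be the top of $B_v$. With the convention $\nu_r=0$, it is the first strict ancestor $w$ of $v$ such that $\nu_w<\nu_v$.

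Take a point of $\mathcal O$, with components $z_v=(\Lambda_v,G_v,Z_v,\ell_v,g_v,\zeta_v)$. For a group $D$ with top $t$, put

$$C_D=\lambda_tG_t+\sum_{u\in D,\ \sigma(u)=t}\lambda_uZ_u .$$

If $D=A_v\cup B_v$, then $C_D=C_{B_v}+\lambda_vZ_v$. In the triangle with sides $C_{A_v},C_{B_v},C_D$, let $i_v$ and $j_v$ be the angles adjacent to the side $C_D$, so that

$$C_{A_v}\cos i_v+C_{B_v}\cos j_v=C_D,\qquad C_{A_v}\sin i_v=C_{B_v}\sin j_v. \tag{3.3}$$

We define frames recursively, from the largest group down. Put $F_V=R_3(\zeta_r)R_1(i_r)$, where $\cos i_r=\lambda_rZ_r/C_V$. For $D=A_v\cup B_v$ put

$$F_{A_v}=F_D\,R_3(\zeta_v)R_1(i_v),\qquad F_{B_v}=F_D\,R_3(\zeta_v)R_1(-j_v)R_3(-\zeta_v). \tag{3.4}$$

Finally put $F_v=F_{\{v\}}R_3(g_v)$. Together with $\Lambda_v,G_v,\ell_v$, these frames determine a point of $\mathcal C(a)$.

To describe the limit $\varepsilon\to0$, let $\mathsf R_v=R_3(\zeta_v)R_1(\arccos(Z_v/G_v))$ and

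$$X_v^0=\mathsf R_r\cdots\mathsf R_{\sigma^2(v)}\mathsf R_{\sigma(v)}\mathsf R_v\,R_3(g_v)\,\xi(\Lambda_v,G_v,\ell_v).$$

From now on, $O(\cdot)$ estimates hold on a fixed complex neighbourhood of a given compact subset of $\mathcal O$, uniformly in $a$.

**Lemma 3.1.** *For small $\varepsilon$, this construction embeds a neighbourhood of the given compact set analytically into $\mathcal C(a)$. The symplectic form becomes*

$$\sum_v\lambda_v(d\Lambda_v\wedge d\ell_v+dG_v\wedge dg_v+dZ_v\wedge d\zeta_v).$$

*Moreover:*

* **(a)** $X_v=X_v^0+O(\varepsilon)$.
* **(b)** $\partial X_u/\partial z_t=O(\lambda_t/\lambda_u)$ *for all* $u,t$.
* **(c)** *If $D$ is a group with top $t$, then a rotation-invariant function of $(x_u)_{u\in D}$ depends only on $(z_u)_{u\in D\setminus\{t\}}$ and on $\Lambda_t,G_t,\ell_t,g_t$.*

**Proof.** Put $\rho_v=\lambda_v/\lambda_{\sigma(v)}=O(\varepsilon)$. For a group $D$ with top $t$, put $\hat C_D=C_D/\lambda_t=G_t+O(\varepsilon)$. With $A=A_v$, $B=B_v$ and $D=A\cup B$, the laws of cosines and sines give

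$$\cos i_v=\frac{Z_v}{\hat C_A}+\rho_v\frac{\hat C_A^2-Z_v^2}{2\hat C_A\hat C_D},\qquad\sin j_v=\rho_v\frac{\hat C_A}{\hat C_B}\sin i_v .$$

So the triangles exist and are nondegenerate, everything is analytic, and $j_v=O(\rho_v)$. This proves (a).

By (3.3) and (3.4),

$$C_AF_A\mathbf e_3+C_BF_B\mathbf e_3=C_DF_D\mathbf e_3.$$

Hence $C_DF_D\mathbf e_3$ is the total angular momentum of the orbits in $D$. The physical state thus determines these vectors, and so all $Z_v$ and $\zeta_r$. Once $F_D$ is known, the direction $F_A\mathbf e_3$ determines $\zeta_v$, and hence $F_A$ and $F_B$. Finally the pericentres determine the $g_v$. So the map is injective.

With $\tilde F=F_DR_3(\zeta_v)$, (3.1) gives

$$C_A\vartheta(F_A)+C_B\vartheta(F_B)=C_D\,\tilde F\mathbf e_3\cdot\varpi(\tilde F)-C_B\,d\zeta_v=C_D\vartheta(F_D)+\lambda_vZ_v\,d\zeta_v .$$

Also $C_V\vartheta(F_V)=\lambda_rZ_r\,d\zeta_r$. Summing over the edges,

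$$\sum_v\lambda_vG_v\vartheta(F_v)=\sum_v\lambda_v(G_v\,dg_v+Z_v\,d\zeta_v).$$

With (3.2), this gives the symplectic form.

For (b), note that $z_v,\hat C_A,\hat C_B,\hat C_D$ all have $z_t$-derivative $O(\lambda_t/\lambda_v)$. We bound the derivative of each factor in the product defining $X_u$.

* The factor $R_3(\zeta_v)R_1(i_v)$ is a bounded holomorphic function of these quantities, so its derivative is $O(\lambda_t/\lambda_v)$. It occurs only if $u\le v$. The same applies to $F_V$, with $v=r$.
* The factor $R_3(\zeta_v)R_1(-j_v)R_3(-\zeta_v)$ is the identity plus $\rho_v$ times such a function, so its derivative is $O(\lambda_t/\lambda_{\sigma(v)})$. It occurs only if $u\le\sigma(v)$.
* The last factor $R_3(g_u)\xi$ depends only on $z_u$.

In each case the derivative is $O(\lambda_t/\lambda_u)$.

For (c), the vectors $F_D^{-1}x_u$, $u\in D$, involve only the splittings of groups contained in $D$. These involve only the listed variables. ∎

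By (c) with $D=V$, the Hamiltonian does not depend on $(Z_r,\zeta_r)$. These two variables are constants of motion, and $3N-4$ degrees of freedom remain.

## 4. Each variable is driven by one interaction

Put

$$\mathsf T(Y)=\frac{3YY^{\top}-|Y|^2\,\mathrm{Id}}{2|Y|^5}.$$

For an edge $v$, define

$$T_v=\frac{a_v^2}{a_{p(v)}^3}=a_v^{1/2}\nu_v=a_{p(v)}^{1/2}\eta_v,\qquad Q_v=-\kappa_v\,X_v^0\cdot\mathsf T(X^0_{p(v)})X_v^0 .$$

Here $\kappa_v$ is $\mu_v$ times the mass of the cluster $p(v)^\pm$ that does not contain $v$. The function $Q_v$ does not depend on $\varepsilon$.

For a vertex $t$, let $t^*$ be the adjacent edge with the largest $T$. It is either $t$ or a child of $t$. The values of $T$ on the adjacent edges are $a_t^{1/2}\nu_t$ and $a_t^{1/2}\eta_c$, for $c$ a child of $t$. By separation, every other adjacent edge $u$ therefore has $T_u\le\varepsilon T_{t^*}$.

**Proposition 4.1.** *Let $y$ be a component of $z_t$ other than $Z_r,\zeta_r$. Put $v=t$ if $y\in\{Z_t,\zeta_t\}$, and $v=t^*$ otherwise. Then*

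$$\partial_yW=T_v\big(\partial_yQ_v+O(\varepsilon)\big).$$

**Proof.** *Decomposition of $W$.* The function $U_w$ depends only on $x_w$ and the $x_s$ with $s<w$. For $u<w$, let $U_w^{\ge u}$ be $U_w$ with $x_s$ set to zero whenever $a_s<a_u$. Let $U_w^{>u}$ be the same function with $x_u=0$ as well. Put $W_{uw}=U_w^{\ge u}-U_w^{>u}$. The sums telescope, so

$$W=\sum_{u<w}W_{uw}.$$

The function $W_{uw}$ is rotation-invariant. It depends only on the $x_s$ with $s$ in the connected set

$$\Sigma=\{w\}\cup\{s<w:\ a_s\ge a_u\}.$$

In $U_w^{\ge u}$, the bodies below $u$ form two point masses $M_u^\pm$, displaced by $\pm(M_u^\mp/M_u)x_u$ from their barycentre. Neither this barycentre nor any other body moves with $x_u$. The term linear in $x_u$ therefore cancels, and Taylor's formula gives

$$W_{uw}=\frac{a_u^2}{a_w^3}\big(-\kappa_{uw}\,X_u\cdot\mathsf T(X_w)X_u+O(\varepsilon)\big). \tag{4.1}$$

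Here $\kappa_{uw}$ is $\mu_u$ times the mass of the cluster $w^\pm$ that does not contain $u$. The estimate holds on a fixed complex neighbourhood in the variables $X_s$.

Put $\nu_{uw}=a_u^{3/2}/a_w^3$. Lemma 3.1(b) and the chain rule give

$$\partial_yW_{uw}=O(\lambda_t\,\nu_{uw}). \tag{4.2}$$

*Comparison of rates.* Call $(u,w)$ *principal* if $w=p(u)$. Let $b$ be the edge of $\Sigma$ with the least $\nu_b$, and let $D=A_b\cup B_b$. Then $D\supset\Sigma$. We claim that

$$\nu_{uw}=O(\varepsilon\nu_c)\quad\text{for every edge $c$ of $D$, unless $(u,w)$ is principal and }c=u. \tag{4.3}$$

For an edge $c$ of $\Sigma$ this follows from

$$\nu_{uw}/\nu_c=(a_u/a_c)^{3/2}(a_{p(c)}/a_w)^3.$$

For any other edge $c$ of $D$ we have $\nu_{uw}\le\nu_b\le\varepsilon\nu_c$.

*Conclusion.* By (4.1), Lemma 3.1(a) and Cauchy's estimate,

$$\partial_yW_{v\,p(v)}=T_v(\partial_yQ_v+O(\varepsilon)).$$

It remains to show that $\partial_yW_{uw}=O(\varepsilon T_v)$ for every other pair $(u,w)$.

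Suppose first that $(u,w)$ is principal, $t\in\{u,w\}$ and $y\notin\{Z_t,\zeta_t\}$. Then $u$ is an edge adjacent to $t$ and different from $v=t^*$. So $W_{uw}=O(T_u)=O(\varepsilon T_v)$, and Cauchy's estimate applies. Otherwise one of the following cases occurs.

* *$t\notin D$.* The derivative vanishes, by Lemma 3.1(c).
* *$t\in D$ is not the top.* Then $t$ is an edge of $D$. The exception in (4.3) for $c=t$ has already been dealt with. So (4.2) gives the bound $O(\varepsilon\lambda_t\nu_t)=O(\varepsilon T_t)$, and $T_t\le T_v$.
* *$t$ is the top of $D$.* If $y\in\{Z_t,\zeta_t\}$, the derivative vanishes by Lemma 3.1(c). Otherwise let $c$ be the child of $t$ with $u\le c$. It is an edge of $D$, and again the exception in (4.3) has been dealt with. Hence $W_{uw}=O(a_u^{1/2}\nu_{uw})=O(\varepsilon a_c^{1/2}\nu_c)=O(\varepsilon T_c)$, and $T_c\le T_v$. Cauchy's estimate finishes the proof. ∎

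## 5. Twist of the Lidov–Kozai Hamiltonian

On $\{|Z|<G<\Lambda\}\times\mathbb T^3$ consider the Hamiltonian of Lidov [L] and Kozai [K]:

$$\mathcal K=\Lambda^4\Big(3\frac{Z^2}{\Lambda^2}-1+3\psi\Big),\qquad\psi=\Big(1-\frac{G^2}{\Lambda^2}\Big)\Big(2-5\Big(1-\frac{Z^2}{G^2}\Big)\sin^2g\Big).$$

With $P_2(x)=(3x^2-1)/2$, its average over $g$ is

$$\bar{\mathcal K}=\Lambda^2(5\Lambda^2-3G^2)\,P_2(Z/G).$$

Near a regular closed level curve of $\psi$ in the $(G,g)$-annulus, put $J=\frac1{2\pi}\oint G\,dg$. The generating function $\Lambda\ell+Z\zeta+\int G\,dg$ gives analytic action–angle variables $(\Lambda,J,Z,\ell',\phi,\zeta')$. In them $\mathcal K$ depends only on the actions, while $G$, $g$, $\ell-\ell'$ and $\zeta-\zeta'$ depend only on the actions and $\phi$.

**Lemma 5.1.** *Almost every point lies on such a curve. For almost all values of the actions:*

* **(a)** *the $\phi$-averages of $P_2(Z/G)$ and of $G^{-3}P_2(Z/G)$ are nonzero;*
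* **(b)** *the Hessian of $\mathcal K$ in $(J,Z)$ is nondegenerate;*
* **(c)** *the Hessian of $\Gamma^{-3}\mathcal K$ in $(J,Z,\Gamma)$ is nondegenerate for every $\Gamma>0$.*

*Moreover, $\partial_Z^2\bar{\mathcal K}\neq0$ and the Hessian of $\Gamma^{-3}\bar{\mathcal K}$ in $(Z,\Gamma)$ is nondegenerate everywhere.*

We read the twist from the logarithmic singularity at the separatrix, a device also used in [BC2].

**Proof.** By homogeneity take $\Lambda=1$ and $\Gamma=1$. Let $Z\ne0$ and $x=G^2\in(Z^2,1)$. Then

$$\psi=\psi_0\cos^2g+\psi_1\sin^2g,\qquad\psi_0=2(1-x),\quad\psi_1=(1-x)(5Z^2/x-3).$$

For fixed $g$, this is a convex function of $x$, with boundary values $2(1-Z^2)$ and $0$.

Each level $0<\psi<2(1-Z^2)$ is therefore a regular graph over $g\in\mathbb T$. Negative values occur only if $Z^2<3/5$. In that case the only critical points are two minima, at $g=\pm\pi/2$, with value $-(\sqrt3-\sqrt5|Z|)^2$. Each higher negative level consists of two regular ovals.

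Up to a null set we thus have finitely many families of closed curves. Each is parametrised by a connected open set of $(Z,\psi)$, whose boundary contains one of the segments $\{\psi=0,\ 0<\pm Z<\sqrt{3/5}\}$. The averages and determinants in (a)–(c) are analytic on each family. It suffices to show that they are nonzero as $\psi\to0$ from either side, with $Z$ fixed, $0<Z^2<3/5$ and $Z^2\ne1/3$.

Under the flow of $\psi$,

$$\dot x^2=16x(\psi_0-\psi)(\psi-\psi_1)=16(2-2x-\psi)\big(-3x^2+(3+5Z^2+\psi)x-5Z^2\big).$$

The roots of this cubic are analytic in $(Z,\psi)$ near $\psi=0$. They are

$$\tfrac53Z^2+O(\psi),\qquad1-\tfrac12\psi,\qquad1+\frac{\psi}{3-5Z^2}+O(\psi^2).$$

Order them as $x_1<x_2<x_3$. Then $x$ oscillates in $[x_1,x_2]$. The period is a constant multiple of $(x_3-x_1)^{-1/2}\,\mathbf K(m)$, where $\mathbf K$ is the complete elliptic integral with parameter $m$ and $1-m=(x_3-x_2)/(x_3-x_1)$.

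On each side of $\psi=0$, the quantity $1-m$ is $|\psi|$ times a positive analytic function. Classically, $\mathbf K(m)+\pi^{-1}\mathbf K(1-m)\log(1-m)$ is analytic at $m=1$. Since $2\pi|\partial_\psi J|$ is the period, on each side

$$\partial_\psi J=A(Z,\psi)\log|\psi|+B(Z,\psi), \tag{5.1}$$

with $A,B$ analytic at $\psi=0$ and $A(Z,0)\neq0$.

The period diverges, while the time spent outside any neighbourhood of $x=1$ stays bounded. So both averages in (a) tend to $P_2(Z)\ne0$.

Put $L=\big|\log|\psi|\big|$. From (5.1) and its integral in $\psi$, the function $J(Z,\psi)$ satisfies

$$|J_\psi|\asymp L,\qquad|J_{\psi\psi}|\asymp|\psi|^{-1},\qquad J_{\psi Z}=O(L),\qquad J_{ZZ}=O(1).$$

In the $(J,Z)$-plane use the basis $(1,0)$, $(J_Z,1)$, which has determinant one. Differentiate the identity $\psi(J(Z,\psi),Z)=\psi$ once and twice. In this basis the gradient of $\psi(J,Z)$ is $(1/J_\psi,0)$, and its Hessian is

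$$-\begin{pmatrix}J_{\psi\psi}/J_\psi^3&J_{\psi Z}/J_\psi^2\\ J_{\psi Z}/J_\psi^2&J_{ZZ}/J_\psi\end{pmatrix}.$$

The upper left entry tends to infinity in modulus, and the others tend to zero. Since $\mathcal K=3Z^2-1+3\psi$, the Hessian of $\Gamma^{-3}\mathcal K$ is

$$\begin{pmatrix}\Theta&0&0\\0&6&-18Z\\0&-18Z&12(3Z^2-1)\end{pmatrix}+o(1),\qquad|\Theta|\to\infty .$$

The upper left $2\times2$ minor is $(6+o(1))\Theta$, which proves (b). The lower right $2\times2$ block has determinant $-36(3Z^2+2)\ne0$, which proves (c).

Finally, for fixed $\Lambda$ and $G$, $\bar{\mathcal K}$ is a positive multiple of $3(Z/G)^2-1$. The same lower right block, with $Z/G$ in place of $Z$, gives the last assertion. ∎

## 6. Proof of Theorem A

### 6.1 The blocks

Call a vertex $v$ *free* if $v^*=v$, and *quenched* otherwise. The root is quenched. A free orbit performs Lidov–Kozai cycles. In a quenched orbit, a child makes the pericentre turn too fast for such cycles to occur. This effect is known in the astronomical literature [HPAP].

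At each free vertex, replace $z_v$ by the action–angle variables of Section 5. This change does not depend on $\varepsilon$. At a free vertex Proposition 4.1 gives the same formula for all six derivatives, so it remains valid in the new variables.

Split the variables other than $(Z_r,\zeta_r)$ into blocks as follows. Each block belonging to $v$ has weight $\lambda_k=\lambda_v$.

| Block | Actions | $E_k$ | $f_k$ | Rate |
|---|---|---|---|---|
| every $v$ | $\Lambda_v$ | $1/a_v$ | $-\mu_vM_v/(2\Lambda_v^2)$ | $n_v$ |
| $v$ free | $J_v,Z_v$ | $T_v$ | $Q_v$ | $\nu_v$ |
| $v$ quenched | $G_v$ | $T_{v^*}$ | $Q_{v^*}$ | $\eta_{v^*}$ |
| $v\ne r$ quenched | $Z_v$ | $T_v$ | $Q_v$ | $\nu_v$ |

In each row, $\omega_k=E_k/\lambda_k$ is a constant multiple of the listed rate. Distinct blocks have distinct rates, and we order the blocks by decreasing rate.

Then (2.1) follows from separation, Proposition 4.1 and the bound $T_{v^*}=O(\varepsilon/a_v)$. We may take $K_0=6K+1$. It remains to verify (I) and (T).

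### 6.2 Successive integrability

Let $\Pi=\mathrm{Id}-3\mathbf e_3\mathbf e_3^\top$. In this subsection a subscript on $\langle\cdot\rangle$ names the angle averaged. For a single orbit, with $X=\mathsf RR_3(g)\xi$, we have

$$\big\langle\mathsf T(R_3(g)\xi)\big\rangle_\ell=\frac{\Pi}{4\Lambda^3G^3}, \tag{6.1}$$

$$\big\langle\mathsf R\,\Pi\,\mathsf R^\top\big\rangle_\zeta=P_2(Z/G)\,\Pi, \tag{6.2}$$

$$\langle X\cdot\Pi X\rangle_\ell=\tfrac12\mathcal K. \tag{6.3}$$

To check these, let $e$ be the eccentricity, $f$ the true anomaly, and $\cos i=Z/G$.

* Formula (6.1) follows from $|\xi|^{-3}d\ell=(\Lambda G)^{-3}(1+e\cos f)\,df$.
* In (6.2), both sides are symmetric, traceless and invariant under $R_3$, and their $(3,3)$ entries agree.
* Formula (6.3) follows from $X\cdot\mathbf e_3=\sin i\,(\xi_1\sin g+\xi_2\cos g)$ and the averages $\langle\xi_1^2\rangle_\ell=\frac12\Lambda^4(1+4e^2)$, $\langle\xi_2^2\rangle_\ell=\frac12\Lambda^4(1-e^2)$ and $\langle\xi_1\xi_2\rangle_\ell=0$.

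Fix an edge $v$. Put $p=p_0=p(v)$ and $p_{i+1}=\sigma(p_i)$. These vertices are the successive record minima of $\nu$ along the ancestors of $v$. Hence $p_j=\sigma(v)$ for some $j\ge0$, and $\nu_{p_i}>\nu_v$ for $i<j$.

Up to a common rotation, which does not affect $Q_v$,

$$X_v^0=\mathsf R_vR_3(g_v)\xi_v,\qquad X_p^0=\mathsf R_{p_{j-1}}\cdots\mathsf R_{p_0}R_3(g_p)\xi_p .$$

The angles of rate greater than $\nu_v$ include:

* $\ell_v$ and $\ell_p$ (or their primed versions);
* all angles of $p_0,\dots,p_{j-1}$, since every block of a vertex $t$ has rate at least $\nu_t$;
* $g_v$, if $v$ is quenched.

Apply (6.1), then (6.2) $j$ times, then (6.3). The average of $Q_v$ over all angles of rate greater than $\nu_v$ is

$$-\tfrac18\kappa_v\,\tau_v\,\mathcal K_v. \tag{6.4}$$

Here $\mathcal K_v=\mathcal K(\Lambda_v,J_v,Z_v)$ if $v$ is free, and $\mathcal K_v=\bar{\mathcal K}(\Lambda_v,G_v,Z_v)$ if $v$ is quenched. The factor $\tau_v$ is

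$$\tau_v=\begin{cases}(\Lambda_pG_p)^{-3},&j=0,\\[4pt] \Big\langle\dfrac{P_2(Z_p/G_p)}{\Lambda_p^3G_p^3}\Big\rangle_{\phi_p}\ \displaystyle\prod_{0<i<j}\big\langle P_2(Z_{p_i}/G_{p_i})\big\rangle_{\phi_{p_i}},&j\ge1,\end{cases}$$

where no average is taken at a quenched vertex.

If $j=0$ and $p$ is free, then $\tau_v$ still depends on the slower angle $\phi_p$. In all other cases it depends only on actions. It never depends on the variables of $v$. By Lemma 5.1(a), it has no zeros once a closed null set of actions is removed.

This gives (I) for the block of rate $\nu_v$, with $c_k=-\kappa_v\tau_v/8$ and $w_k=\partial_{I_k}\mathcal K_v$.

Next consider the block $(G_p,g_p)$ of a quenched vertex $p$, and let $v=p^*$. Then $\nu_v>\eta_v>\nu_p$, so $j=0$. As $G_p$ is an action, (6.4) depends only on actions. This block is slower than $\nu_v$, so (I) holds with $c_k=1$.

For the blocks $\Lambda_v$, (I) is trivial.

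### 6.3 Twist

Collect the blocks with the same function $f_k$ into a *class*. The blocks in a class share the same $E_k$. The class of $Q_v$ consists of the block of rate $\nu_v$, together with the block $G_p$ if $p^*=v$.

By (6.4), $\langle Q_v\rangle$ depends only on the actions of its own class and on the following ones. All of them lie in blocks with $E_k>T_v$:

* $\Lambda_v$ and $\Lambda_p$;
* $G_v$, if $v$ is quenched, with $E_k=T_{v^*}$;
* the actions of $p_i$ for $i<j$, with $E_k\ge T_{p_i}=a_{p_i}^{1/2}\nu_{p_i}$;
* $G_p$ or $(J_p,Z_p)$, if $j=0$ and $p^*\ne v$, with $E_k=T_{p^*}$.

So the Jacobian matrix in (T) is block triangular when the classes are ordered by $E_k$. Up to nonzero constants, its diagonal blocks are:

* $\partial^2_{\Lambda_v}(\Lambda_v^{-2})$;
* if $p^*\ne v$, the factor $\langle\tau_v\rangle$ times the Hessian of $\mathcal K_v$, taken in $(J_v,Z_v)$ for $v$ free and in $Z_v$ for $v$ quenched;
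* if $p^*=v$, the factor $\Lambda_p^{-3}$ times the Hessian of $G_p^{-3}\mathcal K_v$, taken in the same variables and $G_p$.

By Lemma 5.1, all of them are nondegenerate outside a closed null set. This proves (T) there.

### 6.4 Conclusion

Choose finitely many disjoint compact subsets of $\mathcal O$, each a product of an action box and a torus in the variables of §6.1. Choose them so that (I) and (T) hold on each, and so that together they fill a proportion at least $1-\beta/2$ of $\mathcal O$. This choice does not depend on $\varepsilon$.

Apply Theorem 2.1 to each of them, treating $(Z_r,\zeta_r)$ as constants. For small $\varepsilon$, KAM tori of dimension $3N-4$ fill a proportion at least $1-\beta$ of $\mathcal O$, and each $\Lambda_v^2$ varies by at most $\beta$ on each torus.

By Lemma 3.1, the union of our compact sets embeds in $\mathcal C(a)$, with Liouville measure equal to $\prod\lambda_v^3$ times Lebesgue measure. The whole cell has measure $\prod\lambda_v^3\cdot\operatorname{meas}\mathcal O$. So the tori fill the same proportion of $\mathcal C(a)$. The eccentricities $(1-G_v^2/\Lambda_v^2)^{1/2}$ stay in a compact subset of $(0,1)$. This proves the spatial case.

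### 6.5 The planar case

Fix the direction of each orbit and use the planar Delaunay variables $z_v=(\Lambda_v,G_v,\ell_v,g_v)$, with $0<G_v<\Lambda_v$. Now $X_v=X_v^0$ depends only on $z_v$. The proof of Proposition 4.1 applies with $\Sigma$ in place of $D$.

Use the blocks $(\Lambda_v,\ell_v)$ as before. For every $v$, use the block $(G_v,g_v)$ with $E_k=T_{v^*}$ and $f_k=Q_{v^*}$. Its rate is $\nu_v$ if $v^*=v$, and $\eta_{v^*}$ otherwise.

The angles $\ell_v$ and $\ell_p$ are faster than both $\nu_v$ and $\eta_v$. The average of $Q_v$ over them is

$$-\tfrac18\kappa_v\,\Lambda_v^2(5\Lambda_v^2-3G_v^2)\,(\Lambda_pG_p)^{-3}.$$

It depends only on actions, which gives (I). Its Hessian in $(G_v,G_p)$ has diagonal entries of opposite signs, so all its principal minors are nonzero. The triangularity argument of §6.3 then gives (T), and we conclude as in §6.4. ∎

## 7. Proofs of the corollaries

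The logarithms of the rates are pairwise distinct linear forms in $s=(\log a_v)_v$.

**Corollary B.** Choose $s$ with $s_v<s_{p(v)}$ at which these forms take values differing by at least $1$. Then $a_v=\delta^{-s_v}$ is $(\delta,K)$-separated, with $K$ independent of $\delta$. For small $\delta$, Theorem A gives a set of positive measure of quasi-periodic solutions.

Along them, $|q_i-q_j|$ stays comparable to $a_w$ for $i\in w^+$ and $j\in w^-$. So they are bounded and collision-free. Their energy is negative, since $W=o(\sum 1/a_v)$.

The scaling $(x,y)\mapsto(cx,c^{-1/2}y)$ preserves the class of such solutions. It multiplies volume by a positive power of $c$, and energy by $c^{-1}$. The first assertion follows, and the second follows by Fubini's theorem. ∎

**Corollary C.** Let $\beta>0$. There is $c>0$ such that, with probability at least $1-\beta$, the linear forms take values differing by at least $2cL$. By homogeneity, $c$ does not depend on $L$. All the differences are $O(L)$.

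Partition the states into cells $\mathcal C(a)$ with $a_v\in2^{\mathbb Z}$. The cells meeting the boundary of the polytope have total probability $O(1/L)$, and we discard them. For large $L$, every remaining cell that contains a point of the above event is $(e^{-cL},K)$-separated, with $K$ independent of $L$.

On such a cell, divide each semi-major axis by $a_v$. The conditional law and the normalised Liouville measure then become two fixed probability measures, independent of the cell. The first is absolutely continuous with respect to the second.

By Theorem A, the conditional probability of not lying on a KAM torus therefore tends to zero, uniformly over these cells. So the upper limit of the probability of failure is at most $\beta$, which was arbitrary. ∎
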